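\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\newcommand{\fol}{\mathcal F}
\newcommand{\DP}{\Delta^{\perp}}
\newcommand{\Abn}{\operatorname{Abn}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Sharp thresholds for the minimal rank Sard Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Belotto da Silva, Parusi\'nski and Rifford proved the minimal rank Sard Conjecture for analytic distributions whose abnormal foliation is splittable. We replace splittability by a growth condition on the leaves, with the optimal exponent, and we extend the theorem to smooth distributions. With no condition on the foliation, the conjecture holds in rank $m$ if and only if $m\le 3$, in both the smooth and the analytic categories. In particular, there is an analytic bracket generating distribution of rank $4$ on $\R^5$ for which any two points are joined by a singular horizontal path.
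\end{abstract}

\maketitle

\section{Introduction}

This paper is about the \emph{minimal rank Sard Conjecture} of sub-Riemannian geometry. Belotto da Silva, Parusi\'nski and Rifford \cite[Theorem 1.1]{bpr} proved it under two hypotheses: the distribution is real-analytic, and its abnormal foliation is \emph{splittable}. We study how far these hypotheses can be relaxed.

Let $\Delta$ be a bracket generating distribution of rank $m$ on a connected manifold $M$ of dimension $n$, with $2\le m<n$. The \emph{rank} of a horizontal path $\gamma\in W^{1,2}([0,1],M)$ is the rank at $\gamma$ of the end-point map based at $\gamma(0)$. It lies between $m$ and $n$. The path is \emph{singular} if its rank is less than $n$, and has \emph{minimal rank} if its rank is $m$. The Sard Conjecture predicts that the singular paths issuing from a point $x$ reach a set of measure zero. The minimal rank Sard Conjecture predicts the same for the set $\Abn^m_\Delta(x)$ reached by paths of minimal rank. The two statements coincide in corank one.

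A strong form of the Sard Conjecture holds for analytic distributions in dimension three \cite{bfpr}. In the smooth category, \cite{bprgeneric} proves the minimal rank conjecture for generic distributions, and for corank one distributions whose abnormal foliation has constant rank $0$ or $1$ off a null set. This covers $(m,n)=(3,4)$. The same paper identifies $(m,n)=(4,5)$ as the first open case in corank one, even for analytic distributions. More recently, Lerario, Rizzi and Tiberio \cite{lrt} disproved the smooth Sard Conjecture, and Wang and Zelenko \cite{wz} gave an equiregular counterexample. These two examples are not analytic. They have rank two, so they do satisfy the minimal rank conjecture.

\subsection{Main results}
We use the setting of \cite{bprfirst,bpr}. Let $\DP\subset T^*M$ be the annihilator of $\Delta$ without its zero section, $\pi:\DP\to M$ the projection, and $\omega^\perp$ the restriction to $\DP$ of the canonical symplectic form. Let $\mathcal S_0\subset\DP$ be the open set where $\omega^\perp$ attains its maximal rank. On $\mathcal S_0$, the kernel of $\omega^\perp$ defines the \emph{abnormal foliation} $\fol$. If $\Delta$ is analytic, then $\mathcal S_0$ is the essential domain of \cite{bpr} and has full measure.

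In Section \ref{ssec:def} we define \emph{$\kappa$-splittable} foliations, for $\kappa\ge0$. The condition weakens as $\kappa$ grows, and splittable foliations are $0$-splittable. So the following result contains \cite[Theorem 1.1]{bpr}.

\begin{theorem}[Minimal rank Sard Conjecture for $\kappa$-splittable foliations]\label{thm:main}
Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $M$ and $\Delta$ are real-analytic and $\fol$ is $1$-splittable;
\item[(b)] $M$ and $\Delta$ are $C^\infty$ and $\fol$ is $\kappa$-splittable for some $\kappa<1$.
\end{itemize}
Then $\Abn^m_\Delta(x)\cap\pi(\mathcal S_0)$ has measure zero for every $x\in M$. Hence the minimal rank Sard Conjecture holds in case {\rm(a)}, and it holds in case {\rm(b)} whenever $\pi(\mathcal S_0)$ has full measure.
\end{theorem}

In case (b), the restriction to $\pi(\mathcal S_0)$ is necessary, see Remark \ref{rk:S0}. The exponent $1$ is optimal:

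\begin{theorem}[Failure in dimension five]\label{thm:five}
For every $\kappa>1$ there is a real-analytic bracket generating distribution of rank $4$ on $\R^5$ such that:
\begin{itemize}
\item[(i)] any two points of $\R^5$ are joined by a singular horizontal path;
\item[(ii)] for every $\delta>0$, the singular paths of length less than $\delta$ issuing from the origin reach a set with nonempty interior;
\item[(iii)] the abnormal foliation is $\kappa$-splittable.
\end{itemize}
\end{theorem}

We then determine the ranks in which no hypothesis on $\fol$ is needed.

\begin{theorem}\label{thm:ranks}
Let $2\le m<n$.
\begin{itemize}
\item[(i)] If $m\le3$, every smooth bracket generating distribution of rank $m$ satisfies the minimal rank Sard Conjecture.
\item[(ii)] If $m\ge5$, there is a real-analytic bracket generating distribution of rank $m$ on $\R^n$ such that $\Abn^m_\Delta(x)=\R^n$ for every $x$.
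\item[(iii)] If $m=4$, there is a smooth bracket generating distribution of rank $4$ on $\R^n$ such that $\Abn^4_\Delta(0)$ has nonempty interior.
\end{itemize}
\end{theorem}

Theorems \ref{thm:five} and \ref{thm:ranks} give at once:

\begin{corollary}
In the smooth category, and also in the analytic category, the minimal rank Sard Conjecture holds for all distributions of rank $m$ if and only if $m\le3$. It holds for all distributions in dimension $n$ if and only if $n\le4$. The Sard Conjecture holds for all corank one distributions in dimension $n$ if and only if $n\le4$.
\end{corollary}

Every pair $(m,n)$ is thus decided in the smooth category. In the analytic category, we do not decide the pairs $(4,n)$ with $n\ge6$. We also do not know whether $\kappa=1$ is allowed in Theorem \ref{thm:main}(b).

\subsection{Witness transverse sections}
The plan of the proof of Theorem \ref{thm:main} is that of \cite{bpr}. A power $\eta$ of $\omega^\perp$ defines an invariant transverse measure for $\fol$, and it vanishes outside $\mathcal S_0$. One constructs a \emph{witness section} of small transverse measure, which can be reached along the leaves, within bounded length, from the points where $|\eta|=\eps$.

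The construction in \cite[Section 3]{bpr} is subanalytic, and it is pointed out in \cite{bprgeneric} that such sections may not exist for smooth foliations. We show in Theorem \ref{thm:witness} that they exist once a null set of leaves is discarded, with measure $o(\eps^\kappa)$ for any $\kappa<1$. The tool is Yomdin's method of Taylor approximation and semialgebraic parametrization \cite{yomdin,gromov}. In the analytic case we obtain the bound $o(\eps)$.

\subsection{$\kappa$-splittable foliations}\label{ssec:def}
Let $(N,g)$ be a complete Riemannian manifold of dimension $d$. Let $\eta$ be a smooth closed $r$-form on $N$, $r\ge1$, which is \emph{decomposable}: at each point it is a wedge product of $r$ covectors, possibly zero. Its kernel defines a foliation $\fol$ of codimension $r$ on $U=\{\eta\ne0\}$. The abnormal foliation is the case $N=\DP$, $\eta=(\omega^\perp)^{r/2}$, where $r$ is the maximal rank of $\omega^\perp$. Here $r>0$ because $\dim\DP>n$.

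A \emph{leaf path} is a Lipschitz path in a leaf. A \emph{local transverse section} is an embedded open $r$-disc in $U$ transverse to $\fol$. We write $p\sim_{\ell,\eps}q$ if $p$ and $q$ are joined by a leaf path of length at most $\ell$ on which $|\eta|_g\ge\eps$. For $\eps>0$ this relation is closed, by the Arzel\`a--Ascoli theorem.

\begin{definition}\label{def:kappa}
The foliation $\fol$ is $\kappa$-splittable if the following holds. Given a local transverse section $S$, a number $\ell>0$ and a measurable set $E\subset S$ of positive measure, there are a measurable set $F\subset E$ of positive measure and $C>0$ such that
\[
\#\{q\in F \mid q\sim_{\ell,\eps}p\}\le C\eps^{-\kappa}\qquad\forall p\in F,\ \forall\eps\in(0,1).
\]
\end{definition}

We may take $F$ compact. The paths involved then stay in a compact set, so the definition does not depend on the complete metric $g$. Splittability \cite[Definition 1.3]{bpr} asks for a set $F$ in which no two distinct points are joined by a leaf path of length at most $\ell$. It gives the bound above with $C=1$ and $\kappa=0$.

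\subsection{Paper structure}
Section \ref{sec:split} collects basic facts on $\kappa$-splittability and constructs the foliation behind Theorem \ref{thm:five}. Witness sections are built in Section \ref{sec:witness}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and Theorems \ref{thm:five} and \ref{thm:ranks} in Section \ref{sec:ranks}. Throughout, ``subanalytic'' means globally subanalytic. We use stratification, definable choice and uniform finiteness as presented in \cite[Section 4]{dm}.

\section{$\kappa$-splittable foliations}\label{sec:split}

\subsection{Holonomy and a sufficient condition}
We keep the notation of Section \ref{ssec:def}. A set of leaves is \emph{negligible} if its union meets every local transverse section in a null set. By Fubini's theorem, this union is then null in $N$.

\begin{lemma}\label{lem:hol}
\begin{itemize}
\item[(i)] Let $S$ be a local transverse section. There are countably many open sets $U_i\subset U$ and smooth maps $h_i:U_i\to S$ with $h_i^*\eta=\eta$, such that whenever $q\in U$ and $p\in S$ lie on the same leaf, $p=h_i(q)$ for some $i$.
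\item[(ii)] Let $W$ be a manifold or a cube, of dimension at most $d$, and let $\psi:W\to N$ be of class $C^d$. The leaves through the points $\psi(w)\in U$ with $(\psi^*\eta)(w)=0$ form a negligible set.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\eta$ is closed, in a foliation chart it is the pull-back of a volume form on the transverse factor. So holonomy preserves $\eta$. Fix a countable foliation atlas, and cover $S$ by countably many open pieces, each of which lies in a chart and meets every plaque of that chart at most once. The holonomy projections to these pieces along finite chains of charts give the maps $h_i$.

In (ii), a point of $S$ on one of the leaves in question is a critical value of some $h_i\circ\psi$. We conclude by Sard's theorem.
\end{proof}

The next observation is the counterpart of \cite[Proposition 2.4]{bpr}.

\begin{proposition}\label{prop:line}
If the leaves of $\fol$ have dimension at most $1$, then $\fol$ is $0$-splittable.
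\end{proposition}

\begin{proof}
Dimension $0$ is trivial. In dimension $1$, choose $F$ in a small piece of $S$ in the middle of a flow box. Then distinct points of $F$ are at distance at least some $\delta>0$ along the leaves. A ball of radius $\ell$ in a leaf contains at most $1+2\ell/\delta$ of them.
\end{proof}

\subsection{Example of a non-splittable foliation in Euclidean space}\label{ssec:example}
In \cite[Section 2.2]{bpr}, a non-splittable foliation is derived from Hirsch's foliation \cite{hirsch}, whose holonomy is the doubling map, by choosing a suitable smooth metric on an abstract manifold. We realize the same mechanism with an analytic form on Euclidean space.

Let $\beta$ be a $1$-form on $\R^4$. A Lipschitz path $c$ is a \emph{characteristic} if $d\beta(\dot c,\cdot)=0$ almost everywhere. It is a \emph{null characteristic} if moreover $\beta(\dot c)=0$ almost everywhere.

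\begin{proposition}\label{prop:beta}
Let $k\ge5$ be odd and $\kappa=k/(k-3)$. There is a real-analytic $1$-form $\beta$ on $\R^4$ with $\beta\wedge d\beta=0$ and $d\beta\not\equiv0$, such that $\beta$ and $d\beta$ vanish at the origin and the following hold.
\begin{itemize}
\item[(i)] Every point is joined to the origin by a null characteristic. For every $\delta>0$, the points joined to the origin by one of length less than $\delta$ contain a nonempty open set.
\item[(ii)] Every $\tau\in\R$ is the integral of $\beta$ over a characteristic loop based at the origin, whose length tends to $0$ as $\tau\to0$.
\item[(iii)] Take $\eta=d\beta$ and the Euclidean metric. Every point of $\{d\beta\ne0\}$ lies in a foliation chart $O$ with this property: for every $\ell$ there is $C$ such that, for $p\in O$ and $0<\eps<1$, the set $\{q\in O\mid q\sim_{\ell,\eps}p\}$ meets at most $C\eps^{-\kappa}$ plaques of $O$.
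\end{itemize}
\end{proposition}

We first construct a flat affine connection over a twice punctured plane. Set $a=(\log2)/2\pi$. Let $A$ be the real-analytic function on $\R$ such that
\begin{equation}\label{eq:ode}
A(0)=1,\qquad B'=a(A+2vA'),\quad\text{where } B(v):=v(1+v^2)A'(v).
\end{equation}
To see that it exists, write $A=\sum A_jv^j$. The equation becomes
\[
(j+1)^2A_{j+1}=a(2j+1)A_j-(j^2-1)A_{j-1},\qquad A_{-1}=0,\quad A_0=1.
\]
By induction $|A_j|\le2^j$, so the series converges near $0$. It extends analytically to $\R$, because the linear equation \eqref{eq:ode} has no other real singular point. This equation plays the role of the classical isomonodromy equations: it is the flatness condition for the connection below.

On $\Pi=\C\setminus\{\pm1\}$, with coordinate $\zeta=u+iv$, define $D=|\zeta^2-1|^2$ and two real closed $1$-forms by $\mu+i\nu=2\,d\zeta/(\zeta^2-1)$. On $\Pi\times\R$, with coordinates $(\zeta,t)$, set
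\[
\theta=dt+a\bigl(t-uA(v)\bigr)\nu-B(v)\mu .
\]

\begin{lemma}\label{lem:flat}
We have $d\theta=a\,\theta\wedge\nu$.
\end{lemma}

\begin{proof}
With $w=u^2-v^2-1$,
\begin{equation}\label{eq:munu}
\mu=\tfrac2D(w\,du+2uv\,dv),\qquad \nu=\tfrac2D(w\,dv-2uv\,du),\qquad \mu\wedge\nu=\tfrac4D\,du\wedge dv .
\end{equation}
Therefore, by \eqref{eq:ode},
\begin{align*}
d\theta-a\,\theta\wedge\nu&=-a\,d(uA)\wedge\nu-B'\,dv\wedge\mu+aB\,\mu\wedge\nu\\
&=\tfrac2D\bigl[(B'-aA)w-2au^2vA'+2aB\bigr]\,du\wedge dv\\
&=\tfrac{4a}D\bigl[(w-u^2)vA'+B\bigr]\,du\wedge dv=0.\qedhere
\end{align*}
\end{proof}

Add a coordinate $y\in\R^*$. A \emph{lift} of a path in $\Pi$ is a path $(\zeta,t,y)$ above it along which $\theta=0$ and $dy=ay\nu$. These equations are linear in $(t,y)$, so a lift exists for every initial value.

On the universal cover of $\Pi$, let $\phi$ be the primitive of $\nu$ that vanishes at $\zeta=0$. By Lemma \ref{lem:flat}, $e^{a\phi}\theta$ is closed. So it equals $dX$, where $X=t$ at $\zeta=0$. Put $Y=e^{-a\phi}y$. Then
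\begin{equation}\label{eq:XY}
y\theta=Y\,dX,
\end{equation}
and the lifts are the paths along which $X$ and $Y$ are constant. In particular, the end of a lift is unchanged by homotopies in $\Pi$ with fixed ends.

For $\sigma=\pm1$ and $0<\rho\le1/2$, let $\Lambda_{\sigma,\rho}$ be the following loop. It goes from $0$ to $\sigma(1-\rho)$ along the real axis, runs through the circle $\zeta(s)=\sigma(1-\rho e^{-i\sigma s})$, $0\le s\le2\pi$, and returns to $0$ along the real axis.

\begin{lemma}\label{lem:loops}
The lift of $\Lambda_{\sigma,\rho}$ starting at $(0,t,y)$ ends at $(0,2t-\sigma,y/2)$. Along it, $|y|$ does not increase.
\end{lemma}

\begin{proof}
On the real segments, $\nu$ and $B$ vanish, so $t$ and $y$ are constant. On the circle,
\begin{equation}\label{eq:circle}
(\mu+i\nu)(\dot\zeta)=\frac{-2i}{2-\rho e^{-i\sigma s}} .
\end{equation}
Thus $\nu(\dot\zeta)<0$, and $|y|$ decreases. By \eqref{eq:circle}, the equations of the lift along the circle extend analytically to $\rho=0$, where they read $\dot t=a(t-\sigma)$ and $\dot y=-ay$. Since $e^{2\pi a}=2$, their time $2\pi$ map at $\rho=0$ is $(t,y)\mapsto(2t-\sigma,y/2)$. By homotopy invariance and continuity, this map does not depend on $\rho$.
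\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:beta}]
\emph{The form.} For $x\in\R^4$ with $x_1\ne0$, set
\begin{equation}\label{eq:Phi}
u=\frac{x_2^3}{x_1},\qquad v=x_3^3,\qquad t=x_1+\frac{x_4^3}{x_1},\qquad y=G^k,\quad\text{where } G=x_1^5D .
\end{equation}
The functions $x_1^4D$ and $G$ are polynomials in $x$. The zero set of $G$ is
\[
Z=\{x_1=0\}\cup\{x_3=0,\ x_1=\pm x_2^3\}.
\]
Formulas \eqref{eq:Phi} define an analytic homeomorphism $\Phi:\R^4\setminus Z\to\Pi\times\R\times\R^*$. Its inverse is semialgebraic:
\begin{equation}\label{eq:inverse}
x_1=(y^{1/k}/D)^{1/5},\qquad x_2=(ux_1)^{1/3},\qquad x_3=v^{1/3},\qquad x_4=\bigl(x_1(t-x_1)\bigr)^{1/3}.
\end{equation}
We define $\beta=\Phi^*(y\theta)$, and omit $\Phi^*$ from the notation.

The functions $u,t$ have simple poles along $x_1=0$, and $du,dt$ have double poles. By \eqref{eq:munu}, the form $x_1^6D\theta$ is analytic on $\R^4$. Hence so is $G^2\theta=(x_1^4D)(x_1^6D\theta)$. It follows that $\beta=G^{k-2}\cdot G^2\theta$ is analytic on $\R^4$, and that on every compact set
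\begin{equation}\label{eq:vanish}
|\beta|+|d\beta|\le C|G|^{k-3}=C|y|^{1/\kappa}.
\end{equation}
In particular $\beta$ and $d\beta$ vanish on $Z$. By \eqref{eq:XY}, off $Z$ we have locally $\beta=Y\,dX$ and $d\beta=dY\wedge dX$. So $\beta\wedge d\beta=0$ and $d\beta\not\equiv0$.

Consider the lift of a piecewise analytic path, read in $\R^4$ through $\Phi^{-1}$. It is continuous and subanalytic, hence rectifiable. Since $X$ and $Y$ are constant along it, its arc length parametrization is a null characteristic.

\smallskip
\emph{A length estimate.} In a subanalytic family of continuous paths, each coordinate has a uniformly bounded number of intervals of monotonicity. Hence, in such a family,
\begin{equation}\label{eq:diam}
\text{length}\le C\cdot\text{diameter}.
\end{equation}
Consider the lifts of $\Lambda_{\sigma,\rho}$ starting at $(0,t_0,y_0)$, with $|t_0|\le1$ and $|y_0|=\rho^{4k}$. By \eqref{eq:circle}, on the circle $t$ and $y/y_0$ are analytic in $(s,\rho,t_0)$ on a neighborhood of $[0,2\pi]\times[0,1/2]\times[-1,1]$. So $t$ is uniformly bounded, and these lifts form a subanalytic family in $\R^4$.

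Along them, $|y|\le\rho^{4k}$, $D\ge\rho^2$, $|u|\le2$ and $|v|\le\rho$. By \eqref{eq:inverse},
\[
|x_1|\le\rho^{2/5},\qquad |x_3|\le\rho^{1/3},\qquad |x_2|+|x_4|\le C\rho^{2/15}.
\]
By \eqref{eq:diam}, such a lift has length at most $C\rho^{2/15}=C|y_0|^{1/(30k)}$. It also stays within a distance of this order from the origin.

Now start at $(0,t_0,y_0)$ with $|t_0|\le1$ and $0<|y_0|\le2^{-4k}$. From $(0,t_j,y_j)$, follow the lift of $\Lambda_{\sigma,\rho}$ with $\rho=|y_j|^{1/(4k)}$ and $\sigma t_j\ge0$. By Lemma \ref{lem:loops}, it ends at $(0,t_{j+1},y_{j+1})$ with $|t_{j+1}|\le1$ and $y_{j+1}=y_j/2$. The infinite concatenation converges to the origin. It is a null characteristic, with
\begin{equation}\label{eq:tail}
\text{length}\le C\sum_{j\ge0}\bigl(2^{-j}|y_0|\bigr)^{1/(30k)}\le C'|y_0|^{1/(30k)}.
\end{equation}

\smallskip
\emph{Proof of {\rm(i)}.} A point $x\in Z$ is joined to the origin by $s\mapsto(s^3x_1,sx_2,sx_3,sx_4)$. This path lies in $Z$, so it is a null characteristic.

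If $x\notin Z$, first lift a polygonal path from $\zeta(x)$ to $0$. Next, run through reversed loops, which act by $t\mapsto(t+\sigma)/2$, with $\sigma t<0$, until $|t|\le1$. Then run through direct loops, keeping $|t|\le1$, until $|y|\le2^{-4k}$. This takes finitely many steps, and \eqref{eq:tail} completes the path.

For the second assertion, let $p=\Phi^{-1}(0,0,y_0)$ with $y_0$ small. For $x$ near $p$, lift the segment from $\zeta(x)$ to $0$. These lifts form a subanalytic family, so by \eqref{eq:diam} their lengths tend to $0$ as $x\to p$. They end at points with $|t|\le1$ and $|y|\le2|y_0|$, and \eqref{eq:tail} applies.

\smallskip
\emph{Proof of {\rm(ii)}.} The map $\Phi$ depends on $x_2,x_3,x_4$ only through their cubes. So its differential has rank at most one at the points of the $x_1$-axis, and $d\beta=0$ there. On this axis $\zeta=0$, $t=x_1$, $y=x_1^{5k}$ and $\beta=x_1^{5k}dx_1$.

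Go from the origin to $(b,0,0,0)$ along the axis, with $b\ge0$, and return by a null characteristic. This is a characteristic loop, over which $\beta$ has integral $b^{5k+1}/(5k+1)$. Reversing it changes the sign. By \eqref{eq:tail}, the return path can be chosen so that the length of the loop tends to $0$ with $b$.

\smallskip
\emph{Proof of {\rm(iii)}.} Let $d\beta(p_0)\ne0$, so that $p_0\notin Z$. Cut $\Pi$ along two disjoint half-lines issuing from $\pm1$, which avoid $\zeta(p_0)$ and the segment $(-1,1)$. On the cut plane, use the branches of $\phi,X,Y$ normalized at $0$. There $\phi$ is bounded, so $|Y|$ and $|y|$ are comparable. Choose a small chart $O$ around $p_0$, away from the cuts, whose plaques are the level sets of $(X,Y)$. We may assume that on $O$ the function $X$ is bounded and $Y$ varies by a factor less than $2$.

Let $p,q\in O$ with $p\sim_{\ell,\eps}q$. The connecting path lies in a fixed compact set, so by \eqref{eq:vanish} we have $|Y|\ge c\,\eps^\kappa$ along it, with $c=c(O,\ell)>0$. After a small homotopy of its projection to $\Pi$, and after halving $c$, we may assume that it crosses the cuts transversally and finitely many times.

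Between crossings, $(X,Y)$ is constant. By Lemma \ref{lem:loops}, at a crossing it changes by $(X,Y)\mapsto(2X-\sigma,Y/2)$ or by the inverse map. So $XY$ changes, up to sign, by the smaller of the two values of $|Y|$. Let $\delta$ be the least number of the form $2^j|Y(p)|$, $j\in\Z$, which is at least $c\,\eps^\kappa$. All values of $Y$ along the path are integer multiples of $\delta$. Hence
\[
Y(q)=Y(p),\qquad X(q)Y(q)\in X(p)Y(p)+\delta\Z .
\]
This leaves at most $C\eps^{-\kappa}$ values for $(X,Y)(q)$.
\end{proof}

\begin{remark}
It is asked in \cite[Section 2.1]{bpr} whether an integrable family of analytic $1$-forms on an open subset of $\R^n$ can define a foliation that is not splittable for the Euclidean metric. The forms $d\beta(\partial_{x_j},\cdot)$ on $\R^4$ do. Indeed, by Proposition \ref{prop:beta}{\rm(i)}, every regular point is at finite distance from the singular set along its leaf. By Proposition \ref{prop:escape} below, the foliation is not even $1$-splittable.
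\end{remark}

\section{Witness transverse sections}\label{sec:witness}

Let $I=[0,1]$. For a form on a cube $I^j$, we write $|\cdot|$ for the largest modulus of its coefficients at a point, and $\|\cdot\|_s$ for the $C^s$ norm. We keep the notation of Section \ref{ssec:def}, with $r<d$, and identify a closed coordinate cube of $N$ with $I^d$.

\begin{theorem}\label{thm:witness}
Assume that $\kappa<1$, or that $\kappa=1$ and $\eta$ is analytic near $I^d$. There are $L>0$ and a sequence of values $\eps\to0$ with the following property. For each of them there are an $r$-dimensional manifold $W_\eps$, with at most countably many components, a $C^1$ map $\psi_\eps:W_\eps\to I^d\cap U$, and a negligible set of leaves, such that:
\begin{itemize}
\item[(i)] (small transverse measure) $\int_{W_\eps}|\psi_\eps^*\eta|=o(\eps^\kappa)$;
\item[(ii)] (bounded distance) every point of $I^d$ where $|\eta|=\eps$, unless it lies on one of these leaves, is joined to $\psi_\eps(W_\eps)$ by a leaf path of length at most $L$ contained in $I^d\cap\{|\eta|\ge\eps/8\}$.
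\end{itemize}
\end{theorem}

As in \cite[Section 3]{bpr}, we lower the dimension one step at a time, by following a vector field tangent to the leaves along which a linear function increases. In the smooth case we need the following result \cite{yomdin,gromov,burguet}.

\medskip
\noindent\textbf{Yomdin--Gromov algebraic lemma.} \emph{Let $\Gamma\subset[-2,2]^e$ be a compact semialgebraic set of dimension at most $j$, and let $s\ge1$. Then $\Gamma$ is the union of the images of at most $C$ maps $I^j\to\Gamma$ of class $C^s$, with $C^s$ norm at most $C$. The constant depends only on $e$, $s$, and the number and degrees of the polynomials defining $\Gamma$.}

\begin{lemma}\label{lem:step}
Let $r<j\le d<s$. There is $C=C(d,s)$ with the following property. Let $\xi$ be a decomposable $r$-form of class $C^s$ on $I^j$ with $\|\xi\|_s\le1$, and let $0<\eps\le1$. Then there are at most $C\eps^{-d/s}$ maps $\psi:I^{j-1}\to I^j$ of class $C^{s+1}$ such that:
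\begin{itemize}
\item[(i)] each $\psi$ is $C$-Lipschitz and satisfies $\|\psi^*\xi\|_s\le C\eps$;
\item[(ii)] every point where $\eps/2\le|\xi|\le\eps$ is joined to the image of some $\psi$ by a path tangent to $\ker\xi$, of length at most $C$;
\item[(iii)] these images and paths lie in $\{|\xi|\ge\eps/8\}$.
\end{itemize}
\end{lemma}

\begin{proof}
The kernel of a nonzero decomposable $r$-covector depends continuously on it. By compactness there is $c=c(d)\in(0,1/10)$ with this property. If $\xi_0,\xi_1$ are decomposable $r$-covectors on $\R^j$ with $1/2\le|\xi_0|\le1$ and $|\xi_1-\xi_0|\le3c$, then the orthogonal projection to $\ker\xi_1$ of any unit vector of $\ker\xi_0$ has length at least $1/2$.

Divide $I^j$ into equal cubes of side $h$. Let $\iota$ be the homothety from $I^j$ onto one of them. Let $f$ be the vector of coefficients of $\eps^{-1}\xi$, composed with $\iota$. Its derivatives of order $s$ are at most $h^s/\eps$. Let $P$ be its Taylor polynomial of degree $s-1$ at $0$. We can choose $h$ comparable to $\eps^{1/s}$ so that $\|f-P\|_s\le c$. The number of cubes is then at most $C\eps^{-d/s}$, and it suffices to treat one cube with at most $C$ maps.

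Let $K=\{q\in I^j\mid 1/4\le|P(q)|\le2\}$. On $K$ we have $|f|\ge1/8$. Let $H\subset I^j$ be the union of $\partial I^j$ and of the sets $\{P_J=b\}$, where $P_J$ is a nonconstant component of $P$ and $b\in c\Z\cap[-2,2]$. The graph of $P$ over $H\cap K$ is compact and semialgebraic, of dimension at most $j-1$ and of bounded complexity. By the algebraic lemma, $H\cap K$ is the union of the images of at most $C$ maps $\chi:I^{j-1}\to I^j$ with
\[
\|\chi\|_{s+1}+\|P\circ\chi\|_{s+1}\le C.
\]
Writing $f=P+(f-P)$, we get $\|f\circ\chi\|_s\le C$. Put $\psi=\iota\circ\chi$. The coefficients of $\psi^*\xi$ are sums of products of components of $\eps f\circ\chi$ with minors of $d\psi$. This gives (i).

Now let $1/2\le|f(q_0)|\le1$, so that $q_0\in K$. If $q_0\in H$, the constant path will do. Otherwise, let $O$ be the component of $I^j\setminus H$ containing $q_0$. On $O$, each nonconstant $P_J$ stays between two consecutive multiples of $c$. Hence $|P-P(q_0)|\le c$ on $\overline O$. It follows that $\overline O\subset K$, and that $|f-f(q_0)|\le3c$ on $\overline O$.

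Since $j>r$, there is a unit vector $e\in\ker f(q_0)$. Let $V(q)$ be its orthogonal projection to $\ker f(q)$. This is a $C^1$ vector field on $\overline O$, of length at most $1$, and $\langle V,e\rangle=\langle V,V\rangle\ge1/4$. So its trajectory from $q_0$ reaches $\partial O\subset H\cap K$ in time at most $4\sqrt j$. Its image under $\iota$ gives (ii). Finally, (iii) holds because all the images and paths lie in $\iota(K)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:witness} for $\kappa<1$}
Fix an integer $s>d$ with $1-d/s>\kappa$. Multiplying $\eta$ by a constant, we may assume that $\|\eta\|_s\le1$. For $j=d-1,\dots,r$ we construct a countable family $\mathcal P_j$ of $C^{s+1}$ maps $\Psi:I^j\to I^d\cap\{|\eta|\ge\eps/8\}$. They are $C$-Lipschitz and satisfy
\begin{equation}\label{eq:sum}
\sum_{\Psi\in\mathcal P_j}\|\Psi^*\eta\|_s\le C\eps^{1-d/s},
\end{equation}
with $C$ independent of $\eps$.

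Lemma \ref{lem:step}, applied to $\eta$ and $\eps$, gives $\mathcal P_{d-1}$. Suppose that $\mathcal P_j$ is constructed and $j>r$. For each $\Psi\in\mathcal P_j$ with $\Psi^*\eta\not\equiv0$, apply the lemma to the decomposable form $\Psi^*\eta/\|\Psi^*\eta\|_s$, once for each value $2^{-i}$, $i\ge0$, of the parameter. Let $\mathcal P_{j-1}$ consist of all the resulting maps $\Psi\circ\psi$. For fixed $\Psi$,
\[
\sum_\psi\|(\Psi\circ\psi)^*\eta\|_s\le C\,\|\Psi^*\eta\|_s\sum_{i\ge0}2^{-i(1-d/s)}\le C'\,\|\Psi^*\eta\|_s .
\]
So \eqref{eq:sum} persists.

Let $W_\eps$ be the disjoint union of open $r$-cubes indexed by $\mathcal P_r$, and let $\psi_\eps$ be given by the maps of $\mathcal P_r$. Then (i) follows from \eqref{eq:sum}.

Discard the leaves through the points $\Psi(w)$ with $\Psi\in\bigcup_j\mathcal P_j$ and $(\Psi^*\eta)(w)=0$. Discard also the leaves that meet $\Psi(\partial I^r)$ for some $\Psi\in\mathcal P_r$. By Lemma \ref{lem:hol}(ii), these leaves form a negligible set.

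Take a point with $|\eta|=\eps$ on any other leaf. By Lemma \ref{lem:step}, it is joined to a point $\Psi(w)$ with $\Psi\in\mathcal P_{d-1}$. Suppose that we have reached $\Psi(w)$ with $\Psi\in\mathcal P_j$, $j>r$. Then $(\Psi^*\eta)(w)\ne0$. So the lemma, for a suitable $i$, joins $w$ to the image of some $\psi$. The connecting path is tangent to $\ker\Psi^*\eta$, and $\Psi^*\eta\ne0$ along it.

If $\eta=\alpha_1\wedge\dots\wedge\alpha_r$ at a point and $\Psi^*\eta\ne0$ there, then $\ker\Psi^*\eta=\bigcap_i\ker\Psi^*\alpha_i$, and $d\Psi$ maps this space into $\ker\eta$. Thus the image of the connecting path under $\Psi$ is a leaf path of bounded length. After $d-r$ steps we reach $\psi_\eps(W_\eps)$, which proves (ii). \qed

\subsection{Proof of Theorem \ref{thm:witness} in the analytic case}
Let $\mathcal A\subset I^d\cap U$ be subanalytic, closed in $U$, and of dimension $j>r+1$. Stratify it so that $|\eta|$ is analytic on each stratum. At a point of a $j$-dimensional stratum, the tangent vectors lying in $\ker\eta\cap\ker d|\eta|$ form a space of dimension at least $j-r-1\ge1$. By definable choice, there is a subanalytic unit vector field $V$ with values in these spaces. Refine the stratification so that, on each $j$-dimensional stratum, $V$ is $C^1$ and some coordinate of $V$ has constant sign and modulus at least $1/\sqrt d$.

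A maximal forward trajectory of $V$ in such a stratum lives for a time at most $\sqrt d$. So it converges to a point of the frontier of the stratum. Since $|\eta|$ is constant along it, the limit lies in $\mathcal A$, on a stratum of dimension less than $j$. The union of these smaller strata is again subanalytic and closed in $U$.

Start with $\mathcal A=I^d\cap U$ and iterate. We obtain a subanalytic set $\mathcal A$ of dimension at most $r+1$. Every point of $I^d\cap U$ is joined to it by a leaf path in $I^d$, of length at most $d^{3/2}$, along which $|\eta|$ is constant.

Stratify this last set so that $|\eta|$ is analytic on each stratum. Let $T$ be the part of the $(r+1)$-dimensional strata where the restriction of $d|\eta|\wedge\eta$ is nonzero, and orient $T$ by this form. Put $W_\eps=T\cap\{|\eta|=\eps\}$, and let $\psi_\eps$ be the inclusion. Almost every $\eps$ is a regular value of $|\eta|$ on all strata. For such $\eps$, the set $\mathcal A\cap\{|\eta|=\eps\}$ is a finite union of analytic manifolds of dimension at most $r$, and the restriction of $\eta$ to them vanishes outside $W_\eps$. So (ii) follows from Lemma \ref{lem:hol}(ii).

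Integration over a bounded oriented subanalytic manifold is an integral current \cite{hardt,pawlucki}. In particular, the boundary $\partial T$ has a finite mass measure $\|\partial T\|$. By the slicing formula \cite[4.2.1, 4.3.8]{federer}, for almost every $\eps$ the current
\[
\partial\bigl(T\llcorner\{|\eta|\le\eps\}\bigr)-(\partial T)\llcorner\{|\eta|\le\eps\}
\]
is integration over $W_\eps$, oriented by $\eta$. Evaluate it on $\eta$. The first term gives zero because $\eta$ is closed. Therefore
\[
\int_{W_\eps}|\psi_\eps^*\eta|\le C\eps\,\|\partial T\|\bigl(\{0<|\eta|\le\eps\}\bigr)=o(\eps).
\]
This proves (i). \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first prove a statement on foliations, in the setting of Section \ref{ssec:def}. Let $\mathcal B$ be the set of points of $U$ from which some path of finite length, contained in a leaf, converges to a zero of $\eta$.

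\begin{proposition}\label{prop:escape}
Suppose that $\fol$ is $\kappa$-splittable, where either $\kappa<1$, or $\kappa=1$ and $N$, $\eta$ are analytic. Then $\mathcal B$ has measure zero.
\end{proposition}

\begin{proof}
If $r=d$, the leaves are points and $\mathcal B$ is empty. Assume $r<d$. Cover $N$ by the interiors of countably many closed coordinate cubes $Q$, analytic ones if $\kappa=1$. For an integer $\ell\ge1$, let $\mathcal B_{Q,\ell}$ be the set of $p\in U$ such that
\[
\forall\eps\in(0,1/\ell]\quad\exists q\in Q:\qquad |\eta(q)|=\eps\quad\text{and}\quad p\sim_{\ell,\eps/\ell}q .
\]
Here $|\eta|$ is computed in the coordinates of $Q$, where it is comparable to $|\eta|_g$. These sets are closed in $U$. They also cover $\mathcal B$. Indeed, a path converging to a zero of $\eta$ has a tail in some $Q$, and we may stop it at the first point of this tail where $|\eta|=\eps$.

Suppose that some $\mathcal B_{Q,\ell}$ has positive measure. By Fubini's theorem, it meets some local transverse section $S$ in a set $E$ of positive measure. Apply Theorem \ref{thm:witness} to $Q$. There is $\ell'>1$ such that, for all small $\eps$ in the sequence given by that theorem, almost every $p\in E$ satisfies $p\sim_{\ell',\eps/\ell'}\psi_\eps(w)$ for some $w\in W_\eps$.

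Let $F\subset E$ be a compact set given by Definition \ref{def:kappa} for the length $2\ell'$. Consider the closed set
\[
R=\bigl\{(w,p)\in W_\eps\times F\mid p\sim_{\ell',\eps/\ell'}\psi_\eps(w)\bigr\}.
\]
Its projection to $F$ has full measure. Any two points in its fiber over a given $w$ are related by $\sim_{2\ell',\eps/\ell'}$. So this fiber has at most $C\eps^{-\kappa}$ points, with $C$ independent of $\eps$.

By Lemma \ref{lem:hol}(i), $R$ is covered by the graphs of the maps $h_i\circ\psi_\eps$. Remove from each graph the preceding ones. Then $R$ becomes the disjoint union of the graphs of $h_i\circ\psi_\eps$ over Borel sets $W^i\subset W_\eps$, and each $w$ lies in at most $C\eps^{-\kappa}$ of these sets. The area formula and the identity $h_i^*\eta=\eta$ give
\[
0<\int_F\bigl|\eta_{|S}\bigr|\le\sum_i\int_{W^i}|\psi_\eps^*\eta|\le C\eps^{-\kappa}\int_{W_\eps}|\psi_\eps^*\eta| .
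\]
The right-hand side tends to $0$ by Theorem \ref{thm:witness}(i), a contradiction.
\end{proof}

We recall two standard facts, see \cite{hsu}, \cite[Chapter 5]{montgomery} and \cite[Section 3]{bprfirst}. An \emph{abnormal lift} of a horizontal path $\gamma$ is an absolutely continuous path in $\DP$ above $\gamma$, with velocity in $\ker\omega^\perp$ almost everywhere.
\begin{itemize}
\item[(F1)] A nonzero covector at $\gamma(1)$ annihilates the image of the differential of the end-point map if and only if it is the end of an abnormal lift. So $\gamma$ has minimal rank if and only if every point of $\pi^{-1}(\gamma(1))$ is the end of an abnormal lift.
\item[(F2)] For $\lambda\in\DP$, the map $d\pi$ is an isomorphism from $\ker\omega^\perp_\lambda$ onto the kernel of the \emph{Goh form} $(V,V')\mapsto\lambda([V,V'])$ on $\Delta(\pi(\lambda))$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
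Take $N=\DP$ and $\eta=(\omega^\perp)^{r/2}$, so that $U=\mathcal S_0$. Let $\lambda\in\mathcal S_0$ lie above a point of $\Abn^m_\Delta(x)$. By (F1), an abnormal lift joins $\lambda$ to the fiber $\pi^{-1}(x)$.

If this lift leaves $\mathcal S_0$, then $\lambda\in\mathcal B$, which is null by Proposition \ref{prop:escape}. Otherwise, the leaf of $\lambda$ meets $\pi^{-1}(x)$. The restriction of $\omega^\perp$ to this fiber vanishes, and so does that of $\eta$. By Lemma \ref{lem:hol}(ii), such leaves form a negligible set.

Hence $\mathcal S_0\cap\pi^{-1}(\Abn^m_\Delta(x))$ is null. The fiber of $\mathcal S_0$ above each point of $\pi(\mathcal S_0)$ is open and nonempty. By Fubini's theorem, $\Abn^m_\Delta(x)\cap\pi(\mathcal S_0)$ is null.
\end{proof}

\section{Proofs of Theorems \ref{thm:five} and \ref{thm:ranks}}\label{sec:ranks}

We use the following standard criterion.

\begin{lemma}\label{lem:crit}
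Let $\Delta$ be the common kernel of independent $1$-forms $\alpha_1,\dots,\alpha_{n-m}$. Let $\gamma$ be a Lipschitz horizontal path such that each $d\alpha_j(\dot\gamma,\cdot)$ vanishes on $\Delta$ almost everywhere. Then $\gamma$ has minimal rank.
\end{lemma}

\begin{proof}
Write the points of $\DP$ as $\sum c_j\alpha_j$. Up to sign, $\omega^\perp=\sum(dc_j\wedge\alpha_j+c_j\,d\alpha_j)$. So a lift of $\gamma$ is abnormal if and only if $\sum\bigl(\dot c_j\alpha_j+c_j\,d\alpha_j(\dot\gamma,\cdot)\bigr)=0$. By hypothesis, each $d\alpha_j(\dot\gamma,\cdot)$ is a combination of the $\alpha_i$ with bounded coefficients. The condition is therefore a linear differential equation for $(c_j)$, which can be solved with any final value. We conclude by (F1).
\end{proof}

The hypothesis of the lemma is stable under concatenation and reversal of paths.

\subsection{Proof of Theorem \ref{thm:five}}
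Choose an odd $k\ge5$ with $k/(k-3)\le\kappa$, and let $\beta$ be given by Proposition \ref{prop:beta}. On $\R^4\times\R$, with coordinates $(x,z)$, set
\[
\Delta=\ker(dz-\beta).
\]
The iterated brackets of the fields $\partial_{x_j}+\beta(\partial_{x_j})\partial_z$ include the products of $\partial_z$ with all the partial derivatives of the coefficients of $d\beta$. Since $d\beta$ is analytic and not identically zero, one of these is nonzero at each point. So $\Delta$ is bracket generating.

By Lemma \ref{lem:crit}, the horizontal lift of a characteristic is singular. Along it, $z$ changes by the integral of $\beta$. Given $(x,z)$ and $(x',z')$, follow a null characteristic from $x$ to $0$, then a characteristic loop with integral $z'-z$, then a null characteristic from $0$ to $x'$. This proves (i). The length statements in Proposition \ref{prop:beta}(i) and (ii) give (ii).

For (iii), write the points of $\DP$ as $c\,(dz-\beta)$. Since $\beta\wedge d\beta=0$, we also have $d\beta\wedge d\beta=0$. Hence $\omega^\perp$ has maximal rank $4$, and
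\[
\eta=(\omega^\perp)^2=-2c\,dc\wedge dz\wedge d\beta .
\]
The leaves of $\fol$ are thus the leaves of $\ker d\beta$, with $(z,c)$ fixed. On compact sets, $|\eta|_g$ is comparable to $|d\beta|$, and $g$ is comparable to the Euclidean metric. Given $S$ and $E$, choose a compact set $F\subset E$ of positive measure, so small that it lies above a chart $O$ as in Proposition \ref{prop:beta}(iii) and meets each plaque at most once. That proposition then gives the bound of Definition \ref{def:kappa}. \qed

\subsection{Proof of Theorem \ref{thm:ranks}}
(i) Let $\Sigma\subset M$ be the closed set of points at which all brackets of two sections of $\Delta$ lie in $\Delta$. We recall why $\Sigma$ is null. Complete a local frame $(V_i)$ of $\Delta$ to a frame of $TM$. The components of the $[V_i,V_j]$ along the added fields vanish on $\Sigma$. So they vanish to infinite order at any density point of $\Sigma$. At such a point all iterated brackets would lie in $\Delta$, which is impossible.

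If $m\le3$, a nonzero Goh form has rank $2$. By (F2), $\mathcal S_0$ is the set where the Goh form is nonzero. Thus $\pi(\mathcal S_0)=M\setminus\Sigma$, and the leaves of $\fol$ have dimension $m-2\le1$. We conclude by Proposition \ref{prop:line} and Theorem \ref{thm:main}(b).

\smallskip
(ii) Choose polynomials $f_1,\dots,f_{n-m}$ in one variable with $f_j(i)=\delta_{ij}$ and $f_j'(i)=0$, for $1\le i,j\le n-m$. Use coordinates $(x,w,w',z)$ on $\R^4\times\R\times\R^{m-5}\times\R^{n-m}$. With $\beta$ as in Proposition \ref{prop:beta}, let $\Delta$ be the common kernel of the forms $\alpha_j=dz_j-f_j(w)\beta$.

Suppose that $\sum c_j\alpha_j$ annihilates all iterated brackets at some point. As above, $d(\sum c_jf_j\beta)$ then vanishes to infinite order there, hence identically. Restricting to $w=i$ gives $c_i\,d\beta=0$, so $c_i=0$. Thus $\Delta$ is bracket generating.

We have $-d\alpha_j=f_j'\,dw\wedge\beta+f_j\,d\beta$. So Lemma \ref{lem:crit} applies to the following horizontal paths:
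\begin{itemize}
\item $x$ follows a null characteristic, and $(w,w',z)$ is fixed;
\item $x=0$, the point $(w,w')$ moves freely, and $z$ is fixed;
\item $w=i$, $w'$ is fixed, and $x$ follows a characteristic loop based at $0$.
\end{itemize}
A path of the third kind changes $z_i$ by any prescribed amount, and leaves the other $z_j$ fixed. Concatenations of these paths therefore join any two points of $\R^n$.

\smallskip
(iii) We adapt the chain of binary loops of Lerario, Rizzi and Tiberio \cite{lrt}, which goes back to Kupka's example \cite{kupka}. Let $\mathbb G$ be a simply connected nilpotent Lie group of dimension $n-2\ge3$ whose Lie algebra is generated by two elements $e_1,e_2$, for instance a filiform group. Let $L_i$ and $R_i$ be the left and right invariant vector fields defined by $e_i$.

For $j\ge1$, set $u_j=1-1/j$ and $\ell_j=u_{j+1}-u_j$. Let $b$ be a smooth function with compact support in $(0,1)$ and integral $1$, and define
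\[
h(u,v)=\sum_{j\ge1}\frac{2^{-j}}{\ell_j}\,b\Bigl(\frac{u-u_j}{\ell_j}\Bigr)\sin^2\Bigl(\frac{\pi v}{2\ell_j}\Bigr).
\]
This function is smooth, because $\sum_j2^{-j}\ell_j^{-s}<\infty$ for every $s$. On $\R^2\times\mathbb G\cong\R^n$, let $\Delta$ be spanned by
\[
L_1,\qquad L_2,\qquad\partial_v,\qquad V=\partial_u+h(u,v)R_1+h(-u,v)R_2 .
\]
It is bracket generating, since $L_1,L_2$ generate $T\mathbb G$. The fields $\partial_v$ and $V$ commute with $L_1$ and $L_2$. The bracket $[\partial_v,V]$ vanishes above the set
\[
\Gamma=\bigl\{(u,v)\mid\partial_vh(u,v)=\partial_vh(-u,v)=0\bigr\}.
\]
By Lemma \ref{lem:crit}, a Lipschitz path in $\Gamma$, lifted along $V$ and $\partial_v$, has minimal rank. The set $\Gamma$ contains the line $v=0$, the lines $u=u_j$, the segments $[u_j,u_{j+1}]\times\{\ell_j\}$, and the region $|u|\ge1$.

Let $(\delta_j)$ be a sequence in $\{0,1\}$. Go from $(0,0)$ to $(1,0)$, crossing each interval $[u_j,u_{j+1}]$ at height $\delta_j\ell_j$ and changing height along the lines $u=u_j$. Then return along $v=0$. This loop lies in $\Gamma$ and has finite length. Its lift multiplies the $\mathbb G$-coordinate on the left by $\exp(\sum_j\delta_j2^{-j}e_1)$. In this way we obtain $\exp(se_1)$ for every $s\in[0,1]$, and the mirror loops give $\exp(-se_2)$.

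These elements generate $\mathbb G$. So paths of minimal rank from the origin reach all of $\{(0,0)\}\times\mathbb G$. Continuing within $\Gamma$, they reach all of $\{|u|\ge1\}\times\mathbb G$. \qed

\begin{remark}\label{rk:S0}
Take $n=5$ in the last example. The Goh form is nondegenerate where $\partial_vh(u,v)\ne0$ and $R_1\notin\operatorname{Span}(L_1,L_2)$, which is a nonempty open set. So the leaves of $\fol$ are points and $\fol$ is splittable, although the conjecture fails. This is why the conclusion of Theorem \ref{thm:main}{\rm(b)} must be restricted to $\pi(\mathcal S_0)$.
\end{remark}

\end{document}
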